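\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ov}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\tw}{{}^{\tau}}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{ques*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
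\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\title{The lifting problem for moduli spaces of rank two shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that projective moduli spaces of rank two shtukas with at least two legs do not lift to characteristic zero, and that no variety dominating them does either. When the legs lie in distinct Frobenius orbits, we show that every morphism to such a space from a liftable proper scheme, however singular, has image of dimension at most one. This yields smooth projective varieties over $\ov\bF_p$, of every dimension, in which no subvariety of dimension at least two is dominated by a liftable variety. The main step uses partial Frobenius morphisms to prove that shtukas over complete curves have Zariski dense monodromy.
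\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Moduli spaces of shtukas play the role of Shimura varieties over function fields, and in rank two the resemblance is very close. After fixing the positions of the $r$ legs, one obtains a smooth space of dimension $r$ in characteristic $p$. It comes with partial Hasse invariants and partial Frobenius morphisms, as does the reduction modulo $p$ of a Hilbert modular variety. Reductions of Shimura varieties lift to characteristic zero by construction. Drinfeld modular curves also lift, because all smooth curves do. This raises the following question.
\begin{ques*}
Does a projective moduli space of shtukas of dimension at least $2$ lift to characteristic zero? If not, is it dominated by a variety that lifts?
\end{ques*}
We answer both parts negatively in rank two, for every position of the legs. For most positions, the obstruction applies to every subvariety of dimension at least $2$.

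Let $X$ be a geometrically connected smooth projective curve over $\bF_q$ with function field $F$. Let $D$ be a quaternion algebra over $F$, possibly split, and write $U\subseteq X$ for the complement of its ramification locus. Fix a finite closed subscheme $N$ of $U$, an even integer $r\geq2$, an algebraically closed field $k\supseteq\bF_q$, and points $x_1,\dotsc,x_r$ of $(U\smallsetminus N)(k)$. Write $\Sht$ for the moduli stack over $k$ of shtukas for $D$ with level $N$ and with minuscule legs at the $x_i$; see \ref{ss:definition}. It contains a dense open \emph{ordinary locus}; see \ref{ss:ordinary}.

We say that the legs are \emph{independent} if they lie in pairwise distinct Frobenius orbits of $X(k)$. This holds for generic legs, and also for legs lying over $r$ distinct closed points of $X$.

We use a weak notion of lifting. A proper $k$-scheme $Y$ is \emph{liftable} if there exist a discrete valuation ring $R$ of characteristic zero with residue field $k'\supseteq k$, and a proper flat $R$-scheme whose special fiber has the same reduced subscheme as $Y_{k'}$.
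\begin{thmA}
Let $Y$ be a liftable proper $k$-scheme, let $f:Y\ra\Sht$ be a morphism, and let $Y_0$ be an irreducible component of $Y$. Suppose that the legs are independent, or that $f(Y_0)$ meets the ordinary locus. Then $\dim f(Y_0)\leq1$.
\end{thmA}
When $D$ is ramified at enough places and $N$ is large, the connected components of $\Sht$ are smooth projective varieties of dimension $r$. For them we obtain the following answer to the Question.
\begin{thmB}
Let $S$ be a connected component of $\Sht$ that is a projective variety.
\begin{enumerate}[a)]
\item The variety $S$ is not the image of a liftable proper scheme, and it is not rationally dominated by a liftable smooth proper variety.
\item If the legs are independent, the same holds for every closed subvariety of $S$ of dimension at least $2$.
\item If the legs are pairwise distinct, the canonical bundle of $S$ is ample, and $S$ does not even lift formally to characteristic zero.
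\end{enumerate}
\end{thmB}
In particular, for every prime $p$ and every $d\geq2$, there is a smooth projective variety of dimension $d$ over $\ov\bF_p$ whose only subvarieties that are images of liftable proper schemes are points and curves.

The obstruction comes from the level structure covers. For a closed point $v$ of $U\smallsetminus N$ that lies under none of the legs, they give a $\PGL_2(F_v)$-local system $\rho_v$ on $\Sht$. Its coefficient field $F_v$ has characteristic $p$, and this is where shtukas differ from Shimura varieties. We prove that $\rho_v$ remains large on complete curves.
\begin{thmC}
Let $Z$ be a connected smooth projective curve over $k$, and let $Z\ra\Sht$ be a nonconstant morphism. Suppose that the legs are independent, or that the image meets the ordinary locus. Then $\rho_v(\pi_1(Z))$ is Zariski dense in $\PGL_2$.
\end{thmC}
Here is how the proofs go. Iterating partial Frobenius morphisms turns a shtuka over $Z$ into an infinite chain of bundles $\cE_0,\cE_1,\dotsc$ on $X\times Z$, in which $\cE_{j+r}$ is the Frobenius pullback of $\cE_j$. Each $\cE_{j-1}$ is recovered from $\cE_j$ by modifying along a line bundle $B_j$ on $Z$. A determinant computation shows that some $B_i$ has positive degree. Now suppose that $\rho_v$ is reducible on $Z$. Then the fibers of the $\cE_j$ over points of $X$ contain line bundles of nonnegative degree. These detect the $B_j$ of positive degree, which lets us undo the modifications at $x_i$ one at a time. Starting from $\cE_{nr}$, we find that $B_i$ is a pullback under the $q^n$-Frobenius. As this holds for all $n$, we get a contradiction, and Theorem C follows.

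Complex projective varieties behave in the opposite way. Their topological fundamental groups are finitely generated, so a Zariski dense representation into $\PGL_2$ over a field of characteristic $p$ is unbounded for some valuation. By a theorem of Gromov--Schoen, it is then trivial on the general fiber of a map to a curve. We apply this to the generic fiber of a lift of $Y$ and specialize the fibers. Thus $Y_0$ is swept out by divisors on which $\rho_v$ has finite monodromy. Theorem C forces $f$ to contract them, which proves Theorem A. Theorem B follows from the same argument, together with purity of the branch locus and the determinant computation.

\begin{rems*}\hfill
\begin{enumerate}[(1)]
\item The bound in Theorem A is optimal, since smooth curves lift. Some hypothesis on $f(Y_0)$ is also needed. If $r=4$, $x_1=x_2$, $x_3=x_4$, and the modifications alternate in direction, then the shtukas with $\cE_0=\cE_2=\cE_4$ trivial form a copy of $\bP^1\times\bP^1$.
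\item Theorem C shows that the factorization through curves in Proposition \ref{ss:factorization} fails for smooth projective varieties in characteristic $p$.
\item We do not answer the Question in rank greater than two, where trees are replaced by higher-dimensional buildings. We also do not decide whether $S$ lifts to $W_2(k)$.
\end{enumerate}
\end{rems*}

Serre \cite{Ser61} found the first smooth projective variety that does not lift. The closest earlier result to ours is due to van Dobben de Bruyn \cite{vDdB21}, who constructed a surface, inside the cube of a supersingular curve, that is not rationally dominated by any smooth proper variety with a smooth proper lift. The idea of using the fundamental group to produce a map to a curve on the generic fiber, and then specializing it, is his. He uses the Siu--Beauville theorem for this, and his final contradiction comes from endomorphisms of supersingular abelian varieties. Our obstruction differs in that it is inherited by subvarieties. Esnault--Srinivas--Stix \cite{ESS23} give another obstruction to lifting in terms of the fundamental group. The use of trees over local fields of characteristic $p$ to factor rank two representations appears in work of Corlette--Simpson \cite{CS08}. For Drinfeld modules, large monodromy is a theorem of Pink \cite{Pin97}; our proof of Theorem C does not depend on it.

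\subsection*{Outline}
In \S\ref{s:shtukas}, we recall quaternionic shtukas, and we introduce their ordinary locus and their local systems. In \S\ref{s:curves}, we study shtukas over complete curves and prove Theorem C. In \S\ref{s:lifts}, which does not involve shtukas, we study rank two representations of fundamental groups of liftable schemes. In \S\ref{s:lifting}, we deduce Theorem A and Theorem B.

\subsection*{Notation}
A \emph{complete curve} is a connected smooth projective curve over $k$. For a $k$-scheme $T$, we write $X\times T$ for $X\times_{\bF_q}T=X_k\times_kT$, and we write $\pi:X\times T\ra T$ for the projection. We write $\Frob_T$ for the absolute $q$-Frobenius and $\tw(-)$ for pullback along $\id_X\times\Frob_T$. The permutation $x\mapsto x\circ\Frob_k$ of $X(k)$ is denoted by $\sigma$. Fundamental groups are \'etale unless they are marked as topological, and base points are omitted. The dimension of an image means the dimension of its closure.

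\section{Quaternionic shtukas}\label{s:shtukas}
This section sets up the moduli spaces. After recalling their definition and known geometry, we extend a shtuka to an infinite chain and describe each step of the chain by a line bundle. We use these line bundles to compute the tangent bundle and to define the ordinary locus. We end with the local systems $\rho_v$.

\subsection{}\label{ss:definition}
Fix a sheaf $\cD$ of maximal orders in $D$. Also fix signs $\varepsilon_1,\dotsc,\varepsilon_r$, exactly half of which are positive. By a \emph{$\cD$-bundle} on $X\times T$, we mean a locally free right $\cD\boxtimes\cO_T$-module of rank one.
\begin{defn*}
A \emph{shtuka} over a $k$-scheme $T$ consists of
\begin{enumerate}[i)]
\item $\cD$-bundles $\cE_0,\dotsc,\cE_{r-1}$ on $X\times T$, where we put $\cE_r=\tw\cE_0$,
\item for $1\leq j\leq r$, a $\cD$-linear isomorphism $\phi_j:\cE_{j-1}\dashrightarrow\cE_j$ away from $x_j\times T$, which extends to an inclusion $\cE_{j-1}\subset\cE_j$ if $\varepsilon_j=+$ and to an inclusion $\cE_j\subset\cE_{j-1}$ if $\varepsilon_j=-$, with cokernel a rank two vector bundle on $x_j\times T$,
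\item a trivialization $\psi$ of the $\cD$-bundle $\cE_0$ over $N\times T$ such that $\tw\psi\circ\phi=\psi$, where $\phi=\phi_r\circ\dotsb\circ\phi_1$.
\end{enumerate}
We write $\Sht$ for the stack over $k$ that classifies shtukas.
\end{defn*}

\subsection{}\label{ss:geometry}
We use the following known facts; see \cite{Dri87,Laf97} for $r=2$ and \cite{Var04,Ngo06,Lau07} in general. Allowing the legs to vary gives a Deligne--Mumford stack that is smooth of relative dimension $r$ over $(U\smallsetminus N)^r$, and $\Sht$ is one of its geometric fibers. Consider the open and closed substack on which $\cE_0$ has a given degree. If $D$ is ramified at sufficiently many places in terms of $r$, this substack is proper over $(U\smallsetminus N)^r$ \cite{Ngo06,Lau07}. If moreover $N$ is sufficiently large, it is a projective scheme over $(U\smallsetminus N)^r$.

In the proper case, $\Sht$ is nonempty for every choice of legs. Indeed, when all the legs coincide, we can take $\cE_0$ to be trivial and choose modifications that cancel. The image of a smooth proper morphism is open and closed, and $(U\smallsetminus N)^r$ is connected.

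\subsection{}\label{ss:chain}
We extend a shtuka to an infinite chain
\[
\cE_0\dashrightarrow\cE_1\dashrightarrow\cE_2\dashrightarrow\dotsb
\]
by setting $\cE_{j+r}=\tw\cE_j$ and $\phi_{j+r}=\tw\phi_j$. Then $\phi_j$ is a modification at $x_j$ of sign $\varepsilon_j$, where $x_{j+r}=\sigma(x_j)$ and $\varepsilon_{j+r}=\varepsilon_j$. Shifting the index by one is Drinfeld's \emph{partial Frobenius morphism}, and shifting it by $r$ is Frobenius pullback.

Let $y$ be in $U(k)$. Write $O$ for the local ring of $X_k$ at $y$, write $K=k(X)$ for its fraction field, and choose a uniformizer $t$. Tsen's theorem shows that the Azumaya algebra $\cD\otimes O$ is generically split, so it is isomorphic to $M_2(O)$. Fix an idempotent $e$ of rank one in it. Write $\cV_j$ for the rank two vector bundle $\cE_je$ on $T_O=\Spec O\times_kT$, and write $\ov\cV_j=\cV_j/t\cV_j$. The restriction of $\cE_j$ to $T_O$ is isomorphic to $\cV_j\oplus\cV_j$.

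If $x_j\neq y$, then $\phi_j$ identifies $\cV_{j-1}$ with $\cV_j$. If $x_j=y$, then $\phi_j$ (for $\varepsilon_j=+$) or $t\phi_j$ (for $\varepsilon_j=-$) is an injection $\cV_{j-1}\ra\cV_j$ whose cokernel is a line bundle on $T$. Write
\[
A_j\subset\ov\cV_{j-1}\quad\text{and}\quad B_j\subset\ov\cV_j
\]
for the kernel and image of its reduction modulo $t$. These are line subbundles, and $\ov\cV_{j-1}/A_j\cong B_j$. Up to multiplication by a power of $t$, the lattice $\cV_{j-1}$ is the preimage of $B_j$ in $\cV_j$, and the lattice $\cV_j$ is the preimage of $A_j$ in $\cV_{j-1}$. Whenever we mention $A_j$ or $B_j$, they are formed at $y=x_j$.

\subsection{}\label{ss:tangent}
The tangent bundle of $\Sht$ has the following standard description. The Frobenius of $T[\epsilon]$ factors through $T$. So in any first-order deformation of a shtuka, the part of the chain from $\cE_r$ onwards is the constant deformation. Conversely, any deformation of $\cE_0\dashrightarrow\dotsb\dashrightarrow\cE_r$ that keeps $\cE_r$ constant is a deformation of the shtuka, and $\psi$ deforms uniquely. Such a deformation amounts to successively deforming the lines $B_r,B_{r-1},\dotsc,B_1$. Therefore the tangent bundle has a filtration with graded pieces
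\[
B_j^{-1}\otimes(\ov\cV_j/B_j),\qquad1\leq j\leq r.
\]

\subsection{}\label{ss:ordinary}
For $j\geq1$, write $j'$ for the least index greater than $j$ with $x_{j'}=x_j$, if there is one. Then $B_j$ and $A_{j'}$ both lie in $\ov\cV_j=\ov\cV_{j'-1}$, so we get a map of line bundles
\[
h_j:B_j\ra\ov\cV_j/A_{j'}\cong B_{j'}.
\]
These are the \emph{partial Hasse invariants}. At a point of $\Sht(k)$, the lattices $\cV_0,\cV_1,\dotsc$ trace out a path in the tree of homothety classes of $O$-lattices in $K^2$. The map $h_j$ vanishes exactly when the step $\phi_{j'}$ undoes the step $\phi_j$. In particular, $h_j$ and $h_{j+r}$ have the same zero set.
\begin{defn*}
The \emph{ordinary locus} is the open substack of $\Sht$ on which every $h_j$ that is defined is invertible.
\end{defn*}
\begin{lem*}
The ordinary locus is dense in $\Sht$.
\end{lem*}
\begin{proof}
Consider a zero of $h_j$ with $1\leq j\leq r$. By \ref{ss:tangent}, some tangent vector keeps the chain constant from $\cE_j$ onwards and moves $B_j$. It keeps $A_{j'}$ constant, so the derivative of $h_j$ along it is nonzero. Hence the zero locus of $h_j$ is a divisor in the smooth stack $\Sht$.
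\end{proof}
We call a morphism from an irreducible $k$-scheme to $\Sht$ \emph{admissible} if the legs are independent or its image meets the ordinary locus.

\subsection{}\label{ss:tate}
Let $N'$ be a finite closed subscheme of $U$ that is disjoint from the legs. For any shtuka over $T$, the map $\phi$ is an isomorphism over $N'\times T$. By Lang's theorem, the sections $s$ of $\cE_0|_{N'\times T}$ with $\phi(s)=\tw s$ form an \'etale sheaf $\Lambda_{N'}$ on $T$ that is locally free of rank one over the finite ring $H^0(N',\cD)$, and
\begin{equation}\label{eq:lang}
\Lambda_{N'}\otimes_{\bF_q}\cO_T\cong\pi_*(\cE_0|_{N'\times T});
\end{equation}
see \cite{Dri87,Laf97}. In particular, the right-hand side becomes trivial on a finite \'etale cover of $T$.

Fix a closed point $v$ of $U\smallsetminus N$ that lies under none of the legs, along with an isomorphism $\cD_v\cong M_2(\cO_v)$. For connected $T$, the sheaves $\Lambda_{nv}$ with $n\geq1$ define a continuous homomorphism $\pi_1(T)\ra\GL_2(\cO_v)$. Their inverse limit $\Lambda$ is the sum of two copies of the resulting rank two representation. We write
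\[
\rho_v:\pi_1(T)\ra\PGL_2(F_v)
\]
for the projectivization.

\section{Complete curves and partial Frobenii}\label{s:curves}
Our aim here is Theorem C. We first attach a height to a shtuka over a complete curve and express it through the degrees of the $B_j$. We then show that the height is positive for nonconstant admissible families. The heart of the section is a descent along the chain, which turns this positivity into a stability property. Zariski density of monodromy follows from stability.

\subsection{}\label{ss:degrees}
Consider a shtuka over a complete curve $Z$. The degree of $\cE_j|_{y\times Z}$ depends neither on $y$ nor on $j$, because $X_k$ is connected and the $\cE_j$ agree over a dense open subset of $X_k$. Passing from $\cE_0$ to $\cE_r$ multiplies this degree by $q$, so it equals zero. Thus every $\ov\cV_j$ has degree zero. Put
\[
b_j=\deg B_j\quad\text{and}\quad H_j=-\deg R\pi_*\cE_j.
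\]
We call $H_0$ the \emph{height} of the shtuka.
\begin{lem*}
We have $b_{j+r}=qb_j$ and $(q-1)H_0=2(b_1+\dotsb+b_r)$.
\end{lem*}
\begin{proof}
If $\varepsilon_j=+$, then $\cE_j/\cE_{j-1}$ is the sum of two copies of $\ov\cV_j/B_j$, so it has degree $-2b_j$. If $\varepsilon_j=-$, then $\cE_{j-1}/\cE_j$ is the sum of two copies of $\ov\cV_{j-1}/A_j\cong B_j$, so it has degree $2b_j$. In both cases, $H_j-H_{j-1}=2b_j$. Base change along $\Frob_Z$ gives $H_{j+r}=qH_j$. Both formulas follow.
\end{proof}

\subsection{}\label{ss:grassmannian}
We control the height using the usual map from bundles with level structure to Grassmannians. An object on $X\times Z$ is called \emph{constant} if it is pulled back from $X_k$.
\begin{lem*}
Consider a shtuka over a smooth projective variety $T$. There exist a finite \'etale cover $T'\ra T$ and a morphism $\gamma$ from $T'$ to a projective space such that, for every morphism $Z\ra T'$ from a complete curve,
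\begin{enumerate}[a)]
\item the degree of $\gamma^*\cO(1)$ on $Z$ equals $2H_0$,
\item if $\gamma$ is constant on $Z$, then $\cE_0$ and $\phi:\cE_0\dashrightarrow\cE_r$ are constant on $X\times Z$.
\end{enumerate}
\end{lem*}
\begin{proof}
Choose a line bundle $L_1$ on $X_k$ such that, for all $s$ in $T(k)$, the bundle $\cE_{0,s}\otimes L_1$ is globally generated and has no $H^1$. Next, choose $L_2$ such that $\cE_{0,s}\otimes L_1\otimes L_2$ has no $H^1$, and such that the kernel of
\[
H^0(\cE_{0,s}\otimes L_1)\otimes\cO\ra\cE_{0,s}\otimes L_1
\]
becomes globally generated after twisting by $L_2$. Finally, choose $N'$ as in \ref{ss:tate} of such large degree that no nonzero section of $\cE_{0,s}\otimes L_1$ or $\cE_{0,s}\otimes L_1\otimes L_2$ vanishes on $N'$.

Let $T'\ra T$ be a finite \'etale cover that trivializes \eqref{eq:lang}. On $T'$, restriction to $N'$ exhibits
\[
P_1=\pi_*(\cE_0\otimes L_1)\quad\text{and}\quad P_2=\pi_*(\cE_0\otimes L_1\otimes L_2)
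\]
as subbundles of trivial bundles. This gives a morphism to a product of two Grassmannians. Let $\gamma$ be its composite with the Pl\"ucker and Segre embeddings, so that $\gamma^*\cO(1)=(\det P_1\otimes\det P_2)^{-1}$. Since the bundles $\cE_0|_{y\times Z}$ have degree zero, both $P_1$ and $P_2$ have degree $-H_0$ on $Z$. This proves a).

Suppose that $\gamma$ is constant on $Z$. Then $P_1$ and $P_2$ are trivial on $Z$. Because $Z$ is complete, the multiplication map $P_1\otimes H^0(L_2)\ra P_2$ is constant, and hence so is its kernel $Q$. Our choice of $L_2$ shows that $\cE_0\otimes L_1$ is the cokernel of the constant map $L_2^{-1}\boxtimes Q\ra\cO\boxtimes P_1$. Therefore $\cE_0$ and $\cE_r=\tw\cE_0$ are constant. Now $\phi$ is a global section of the constant bundle $\mathcal{H}om(\cE_0,\cE_r)(x_1+\dotsb+x_r)$, so it is constant too.
\end{proof}

\subsection{}\label{ss:positive}
For admissible curves, this gives a point of $X_k$ at which all sufficiently late modifications are positive.
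\begin{lem*}
Let $Z\ra\Sht$ be a nonconstant admissible morphism from a complete curve. Then there exists $1\leq i\leq r$ such that $b_j>0$ for all $j\geq i$ with $x_j=x_i$.
\end{lem*}
\begin{proof}
Lemma \ref{ss:grassmannian} shows that $H_0\geq0$. Suppose that $H_0=0$. After replacing $Z$ by a connected finite \'etale cover, the same lemma shows that $(\cE_0,\phi)$ is constant. Consider a general closed point of $Z$ and any $y$ in $U(k)$. The path traced out by $\cV_0,\dotsc,\cV_r$ does not backtrack: either the point is ordinary, or the legs are independent and the path has length at most one. So the path is determined by its ends. The signs $\varepsilon_j$ then determine the lattices within their homothety classes. Hence $(\cE_0,\phi)$ determines all of the $\cE_j$, and it leaves finitely many choices for $\psi$. This contradicts the assumption that $Z\ra\Sht$ is nonconstant.

Thus $H_0>0$, and Lemma \ref{ss:degrees} provides $1\leq i\leq r$ with $b_i>0$. Let $j\geq i$ satisfy $x_j=x_i$. If the legs are independent, then $j=i+mr$ for some $m\geq0$, so $b_j=q^mb_i>0$. If $Z$ meets the ordinary locus, then a composite of partial Hasse invariants gives a nonzero map $B_i\ra B_j$, so $b_j\geq b_i>0$.
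\end{proof}

\subsection{}\label{ss:stability}
We now descend along the chain. The individual steps are elementary modifications along destabilizing subbundles, as in Langton's proof of semistable reduction \cite{Lan75}.
\begin{prop*}
Let $Z\ra\Sht$ be a nonconstant admissible morphism from a complete curve, and let $K'$ be any field extension of $K=k(X)$. Then the pullback of $\cE_0$ to $Z_{K'}$ contains no line bundle of nonnegative degree.
\end{prop*}
\begin{proof}
Suppose that it contains one. Choose $i$ as in Lemma \ref{ss:positive}, and use the notation of \ref{ss:chain} at $y=x_i$. We will show that $q^n$ divides $b_i$ for every $n\geq1$. This is impossible, since $b_i>0$.

Factor $\Frob_Z^n$ as
\[
Z\xrightarrow{\ \Phi\ }Z'\xrightarrow{\ w\ }Z,
\]
where $\Phi$ is the relative Frobenius over $k$. So $\Phi$ is a finite flat $k$-morphism of degree $q^n$, and $w$ is an isomorphism of schemes lying over $\Frob_k^n$. Put $\cE'=(\id_X\times w)^*\cE_0$, so that $\cE_{nr}=\Phi^*\cE'$. The isomorphism $\id_X\times w$ lies over an automorphism of $X_k$. Hence $\cE'$ also contains a line bundle of nonnegative degree after pullback to some field extension of $K$. The restriction of $\cE'$ to $Z'_O$ is the sum of two copies of $\cV'=\cE'e$, so $\cV'$ has the same property.

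We prove the following statement by descending induction on $j$, for $nr\geq j\geq i-1$:
\begin{itemize}
\item[$(*_j)$] There is a vector bundle $\cV'_j$ on $Z'_O$ such that $\cV_j\cong\Phi^*\cV'_j$, and such that $\cV'_j$ and $\cV'$ are isomorphic over $Z'_K$.
\end{itemize}
For $j=nr$, take $\cV'_{nr}=\cV'$. Next, assume $(*_j)$ for some $j\geq i$. If $x_j\neq y$, then $\cV_{j-1}\cong\cV_j$, and $(*_{j-1})$ holds.

So suppose that $x_j=y$. Over an extension of $K$, the bundle $\cV'_j$ has a subsheaf of rank one and nonnegative degree. The corresponding Quot scheme is proper over $O$ and has nonempty generic fiber, so its special fiber is nonempty. After saturating, we obtain a line subbundle $M$ of $\ov\cV{}'_j=\cV'_j/t\cV'_j$ with $\deg M\geq0$. Since $\ov\cV_j=\Phi^*\ov\cV{}'_j$ has degree zero, the line bundle $\ov\cV_j/\Phi^*M$ has degree at most zero. On the other hand, $b_j>0$ by our choice of $i$. So the map $B_j\ra\ov\cV_j/\Phi^*M$ vanishes, and therefore
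\begin{equation}\label{eq:descent}
B_j=\Phi^*M.
\end{equation}
Let $\cV'_{j-1}$ be the preimage of $M$ in $\cV'_j$. Because $\Phi$ is flat, $\Phi^*\cV'_{j-1}$ is the preimage of $B_j$ in $\cV_j$, which is isomorphic to $\cV_{j-1}$. This proves $(*_{j-1})$.

At the step $j=i$, equation \eqref{eq:descent} gives $b_i=q^n\deg M$, as claimed.
\end{proof}

\subsection{}\label{ss:monodromy}
We can now prove Theorem C.
\begin{thm*}
Let $Z\ra\Sht$ be a nonconstant admissible morphism from a complete curve. Then $\rho_v(\pi_1(Z))$ is Zariski dense in $\PGL_2$.
\end{thm*}
\begin{proof}
Suppose not. Over $\ov{F}_v$, the identity component of the Zariski closure has dimension at most $2$. It is therefore solvable, and it fixes a point of $\bP^1$. Our hypotheses persist on finite covers of $Z$. So we may assume that $\pi_1(Z)$ fixes a point of $\bP^1(L)$, for some finite extension $L$ of $F_v$. Then $\Lambda\otimes_{\cO_v}\cO_L$ has a $\pi_1(Z)$-stable saturated submodule $\Lambda'$ of rank one.

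By \eqref{eq:lang}, the sheaves $(\Lambda'/\mathfrak{m}_v^n\Lambda')\otimes_{\bF_q}\cO_Z$ form a compatible system of line subbundles of the pullbacks of $\cE_0$ to $\Spec(\cO_L/\mathfrak{m}_v^n\cO_L)\times_{\bF_q}Z$. Write $\cO_L=\bF_{q'}[[u]]$, and choose an $\bF_q$-embedding of $\bF_{q'}$ into $k$. This selects a connected component of each of these schemes, and it gives a dominant morphism $\Spec k[[u]]\ra X_k$. Grothendieck's existence theorem now yields a line subbundle of the pullback of $\cE_0$ to $Z_{k[[u]]}$. Its special fiber becomes trivial on a finite \'etale cover of $Z$, so it has degree zero. Its generic fiber contradicts Proposition \ref{ss:stability} for $K'=k((u))$.
\end{proof}

\section{Rank two representations and lifts}\label{s:lifts}
We turn to the constraint that a lift imposes on the fundamental group. We start over $\bC$, where we recall the Gromov--Schoen theorem and apply it to representations with coefficients of positive characteristic. We then transfer the conclusion to special fibers of proper flat schemes in mixed characteristic.

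\subsection{}\label{ss:GS}
An action of a group on a tree is \emph{minimal} if it preserves no proper subtree. It is \emph{non-elementary} if it fixes no point, no end, and no unordered pair of ends. The following result goes back to Gromov--Schoen \cite[\S9]{GS92}. See \cite{Py25} for a complete account, and see \cite{CS08} for the case of Bruhat--Tits trees.
\begin{thm*}
Let $M$ be a connected smooth projective variety over $\bC$. Suppose that $\pi_1^{\mathrm{top}}(M)$ acts minimally and non-elementarily on a locally finite tree. Then there is a surjective morphism $g:M\ra C$ with connected fibers onto a smooth projective curve, such that the topological fundamental groups of the smooth fibers of $g$ act trivially on the tree.
\end{thm*}

\subsection{}\label{ss:factorization}
With coefficients of positive characteristic, such an action always exists. The change of valuation in the next proof is a device of Tits \cite{Tit72}.
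\begin{prop*}
Let $M$ be a connected smooth projective variety over $\bC$, let $L$ be a field of positive characteristic, and let $\rho:\pi_1^{\mathrm{top}}(M)\ra\PGL_2(L)$ have Zariski dense image. Then there is a surjective morphism $g:M\ra C$ with connected fibers onto a smooth projective curve, such that $\rho$ is trivial on the smooth fibers of $g$.
\end{prop*}
\begin{proof}
The image $\Gamma$ of $\rho$ is finitely generated, so we may assume that $L$ is finitely generated over its prime field $\bF$. The function $c=\tr^2/\det$ on $\PGL_2$ is nonconstant, so it takes infinitely many values on $\Gamma$. Only finitely many elements of $L$ are algebraic over $\bF$. Hence $c(\delta)$ is transcendental over $\bF$ for some $\delta$ in $\Gamma$.

Complete $c(\delta)^{-1}$ to a transcendence basis of $L$. Send this basis to algebraically independent elements of $\bF((u))$, with $c(\delta)^{-1}$ going to $u$. This extends to an embedding of $L$ into a finite extension $L'$ of $\bF((u))$. Now $|c(\delta)|>1$, so the eigenvalues of a matrix representing $\delta$ have different absolute values. Therefore $\delta$ acts hyperbolically on the Bruhat--Tits tree of $\PGL_2(L')$.

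The ends of this tree form $\bP^1(L')$, so Zariski density shows that $\Gamma$ fixes no end and no pair of ends. Hence $\Gamma$ acts non-elementarily on its minimal invariant subtree, which has at least three ends. An element of $\PGL_2(L')$ that fixes three ends is trivial, so this action is faithful. Now apply Theorem \ref{ss:GS}.
\end{proof}

\subsection{}\label{ss:section}
For the rest of this section, $R$ denotes a complete discrete valuation ring with residue field $k$, whose fraction field $E$ has characteristic zero. Fix an algebraic closure $\ov{E}$ of $E$.
\begin{lem*}
Let $\cW$ be a normal integral scheme that is proper and flat over $R$. Let $W$ be a geometrically connected open subscheme of $\cW_E$ that has an $E$-point. Then $\pi_1(W_{\ov{E}})\ra\pi_1(\cW)$ is surjective.
\end{lem*}
\begin{proof}
Normality shows that $\pi_1(W)\ra\pi_1(\cW)$ is surjective. The $E$-point identifies $\pi_1(W)$ with $\pi_1(W_{\ov{E}})\rtimes\Gal(\ov{E}/E)$. It extends to an $R$-point of $\cW$, and $\Spec R$ is simply connected, so the second factor has trivial image.
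\end{proof}

\subsection{}\label{ss:specialization}
We now specialize the fibers of the map from Proposition \ref{ss:factorization}.
\begin{thm*}
Let $\cY$ be a connected proper flat $R$-scheme, and let $Y_0$ be an irreducible component of $\cY_k$. Let $L$ be a local field of positive characteristic, and let $\rho:\pi_1(\cY_k)\ra\PGL_2(L)$ be a continuous homomorphism. Suppose that $\rho$ has Zariski dense image on some complete curve mapping to $Y_0$.

Then every closed point in some dense open subset of $Y_0$ lies on an irreducible closed subset $Y_1\subset Y_0$ of codimension one, such that $\rho$ has finite image on every complete curve mapping to $Y_1$.
\end{thm*}
\begin{proof}
We have $\pi_1(\cY_k)=\pi_1(\cY)$ by \cite[Exp.~X, Th\'eor\`eme 2.1]{SGA1}. Replacing $E$ by a finite extension changes neither this group nor the reduced special fiber, and we will do so freely.

We may assume that every reduced irreducible component of $\cY_E$ is geometrically integral and has a smooth $E$-point. By flatness, $Y_0$ lies in the closure of one of these components. Write $\cY'$ for the normalization of that closure, and write $n$ for its relative dimension. Then $\cY'\ra\cY$ is finite, $\cY'_k$ has pure dimension $n$, and some component $Y'_0$ of $\cY'_k$ maps onto $Y_0$. Every complete curve mapping to $Y_0$ has a finite cover that maps to $Y'_0$. Passing to a finite cover replaces the monodromy group by a subgroup of finite index. So $\rho$ has Zariski dense image on $\pi_1(\cY')$, and it suffices to prove the conclusion for $Y'_0$.

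The variety $\cY'_{\ov{E}}$ is defined over a countable subfield of $\ov{E}$. Since $\ov{E}$ contains $\bQ_p$, this subfield lies in a subfield isomorphic to $\bC$. Chow's lemma and resolution of singularities then give a smooth projective variety $M$ over $\bC$ with a birational morphism $M_{\ov{E}}\ra\cY'_{\ov{E}}$. Applying Lemma \ref{ss:section} to the smooth locus of $\cY'_E$, we see that
\[
\pi_1(M)=\pi_1(M_{\ov{E}})\ra\pi_1(\cY')
\]
is surjective. The image of $\pi_1^{\mathrm{top}}(M)$ is dense in $\pi_1(M)$, and $\rho$ is continuous. Hence $\rho$ has Zariski dense image on $\pi_1^{\mathrm{top}}(M)$.

Proposition \ref{ss:factorization} provides a morphism $g:M\ra C$. Let $C^\circ\subseteq C$ be a dense open subset over which $g$ is smooth. For any finite \'etale cover of $M$, the number of connected components of its geometric fibers over $C^\circ$ is constant. Therefore $\rho$ is trivial on the fiber of $g$ over every point of $C^\circ(\ov{E})$. Choose a dense open subset $\Omega\subseteq\cY'_{\ov{E}}$ over which $M_{\ov{E}}\ra\cY'_{\ov{E}}$ is an isomorphism, and whose preimage lies over $C^\circ$. After enlarging $E$ and base changing $\cY'$, we may assume that $\Omega$ is defined over $E$. The scheme $\cY'$ remains integral, and we no longer need it to be normal.

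Let $z$ be a closed point of $Y'_0$ that lies on no other component of $\cY'_k$. The local ring of $\cY'$ at $z$ is a noetherian domain, so some one-dimensional integral closed subscheme through $z$ meets $\Omega$. This gives a point $s$ of $\Omega(\ov{E})$ that specializes to $z$. Let $W$ be the fiber of $g|_\Omega$ through $s$. It is smooth and connected of dimension $n-1$, and $\rho$ is trivial on it. Enlarge $E$ again so that $W$ and $s$ are defined over $E$. Write $\ov{W}$ for the closure of $W$ in $\cY'$, and write $\cW$ for the normalization of $\ov{W}$. Lemma \ref{ss:section} shows that $\rho$ is trivial on $\pi_1(\cW)$.

The special fiber of $\ov{W}$ has pure dimension $n-1$ and contains $z$. Let $Y_1$ be one of its irreducible components through $z$. Our choice of $z$ ensures that $Y_1\subset Y'_0$. Since $\cW\ra\ov{W}$ is finite and surjective, every complete curve mapping to $Y_1$ has a finite cover that maps to $\cW$. So $\rho$ has finite image on every such curve.
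\end{proof}

\section{The lifting problem}\label{s:lifting}
It remains to compare \S\ref{s:curves} with \S\ref{s:lifts}. We prove Theorem A first, and we then adapt its proof to rational maps. Together with the ampleness of the canonical bundle, this gives Theorem B. We finish by producing the examples over $\ov\bF_p$.

\subsection{}\label{ss:main}
The following statement is Theorem A.
\begin{thm*}
Let $Y$ be a liftable proper $k$-scheme, let $f:Y\ra\Sht$ be a morphism, and let $Y_0$ be an irreducible component of $Y$ on which $f$ is admissible. Then $\dim f(Y_0)\leq1$.
\end{thm*}
\begin{proof}
Every discrete valuation ring is dominated by a complete one with algebraically closed residue field. Enlarging $k$ affects neither admissibility nor the conclusion. So we may assume that $Y$ is the reduced special fiber of a proper flat scheme $\cY$ over a ring $R$ as in \ref{ss:section}. We may also assume that $\cY$ is connected. Pulling back along $f$ gives a homomorphism
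\[
\rho_v:\pi_1(\cY_k)=\pi_1(Y)\ra\PGL_2(F_v).
\]

Suppose that $\dim f(Y_0)\geq2$. Then $Y_0$ has a dense open subset $Y^\circ$ on which the fibers of $f$ have codimension at least $2$. If the legs are not independent, shrink $Y^\circ$ so that it maps into the ordinary locus.

Let $Y_1$ be an irreducible closed subset of $Y_0$ of codimension at most one that meets $Y^\circ$. Then $f$ is nonconstant on $Y_1\cap Y^\circ$. Any two closed points of an irreducible variety lie on an irreducible curve. Hence there is a morphism $Z\ra Y_1$ from a complete curve such that $Z\ra\Sht$ is nonconstant and admissible. Theorem \ref{ss:monodromy} shows that $\rho_v$ has Zariski dense image on $Z$.

Taking $Y_1=Y_0$, we see that the hypothesis of Theorem \ref{ss:specialization} holds. That theorem provides a subset $Y_1$ of codimension one that meets $Y^\circ$, such that $\rho_v$ has finite image on every complete curve mapping to $Y_1$. This contradicts the previous paragraph.
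\end{proof}

\subsection{}\label{ss:rational}
From now on, let $S$ be a connected component of $\Sht$ that is a projective variety. For smooth sources, we can allow indeterminacy.
\begin{prop*}
Let $Y$ be a liftable connected smooth proper variety, and let $f:Y\dashrightarrow S$ be a rational map that is admissible on its domain of definition. Then $\dim f(Y)\leq1$.
\end{prop*}
\begin{proof}
Enlarge $k$ as in \ref{ss:main}. Since $S$ is proper, $f$ is defined on an open subset $Y'$ whose complement has codimension at least $2$. Purity of the branch locus gives $\pi_1(Y')=\pi_1(Y)$ \cite[Exp.~X, Corollaire 3.3]{SGA1}. So $f^*\rho_v$ extends to a representation $\rho$ of $\pi_1(Y)$.

Let $Z\ra Y$ be a morphism from a complete curve whose image meets $Y'$. Then $Z\dashrightarrow S$ extends to a morphism. The pullbacks of $\rho$ and $\rho_v$ to $Z$ agree on a dense open subset, and hence on $Z$. The proof of Theorem \ref{ss:main} now applies to $\rho$, with $Y^\circ$ chosen inside $Y'$.
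\end{proof}
We have $\dim S=r\geq2$, and Lemma \ref{ss:ordinary} shows that the ordinary locus is dense in $S$. So Theorem \ref{ss:main} and this proposition imply Theorem B.a). When the legs are independent, every morphism is admissible, so they also imply Theorem B.b).

\subsection{}\label{ss:ample}
The next result is Theorem B.c).
\begin{prop*}
Suppose that the legs are pairwise distinct. Then $\omega_S$ is ample, and $S$ is not the special fiber of a flat formal scheme over a complete discrete valuation ring of characteristic zero.
\end{prop*}
\begin{proof}
Apply Lemma \ref{ss:grassmannian} to $T=S$. On any complete curve mapping to $T'$, we see from \ref{ss:tangent} and Lemma \ref{ss:degrees} that
\[
\deg\omega_S=2(b_1+\dotsb+b_r)=(q-1)H_0=\tfrac{q-1}{2}\deg\gamma^*\cO(1).
\]
Because the legs are distinct, the pair $(\cE_0,\phi)$ determines all of the $\cE_j$. Hence Lemma \ref{ss:grassmannian}.b) shows that $\gamma$ contracts no curve. So $\gamma$ is finite, and $\gamma^*\cO(1)$ is ample. Ampleness is a numerical property that can be checked on a finite cover, so $\omega_S$ is ample.

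The relative canonical bundle of a formal lift of $S$ is a lift of $\omega_S$. Grothendieck's existence theorem therefore makes any formal lift algebraic, contrary to Theorem B.a).
\end{proof}

\subsection{}
Finally, let $p$ be a prime and let $d\geq2$. Take $X=\bP^1_{\bF_p}$ and $k=\ov\bF_p$, and choose an even integer $r\geq d$. Choose $D$ and $N$ as in \ref{ss:geometry}, so that $\Sht$ is nonempty with projective components. Place the legs over $r$ distinct closed points of $U\smallsetminus N$, so that they are independent. Let $S_d$ be a smooth complete intersection of dimension $d$ in a connected component of $\Sht$. By Theorem \ref{ss:main}, every morphism from a liftable proper scheme to $S_d$ has image of dimension at most one. By Proposition \ref{ss:rational}, the same is true of every rational map from a liftable smooth proper variety.

\end{document}
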